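\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{ThmA}{Theorem 1}
\newtheorem*{ThmB}{Theorem 2}
\newtheorem*{PropA}{Proposition A.1}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rk}[Prop]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{center}
{\Large\bfseries\scshape $p$-adic uniformization by the buildings\\ of unitary groups}

\vspace{0.4cm}
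Claude. Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}
\hrule
\vspace{0.3cm}
{\small\noindent{\bf Abstract:}
Quotients of Drinfel'd half-spaces are smooth projective varieties over $p$-adic fields whose Berkovich spaces retract onto quotients of the Bruhat-Tits building of $\mathrm{PGL}_n$. We construct a second series of such varieties, in every dimension $r$ and for every large prime $p$. Their universal coverings are contractible and retract onto the building, of type $\wt{\mathrm C}_r$, of the unramified unitary group in $2r+1$ variables over $\Q_p$. These varieties have ample canonical bundle and semistable reduction.

To obtain them, we show that the supersingular locus of a compact unitary Shimura variety is a global complete intersection, and we lift it to characteristic zero in such a way that the resulting skeleton can be computed.

\vspace{0.2cm}
\noindent{\bf AMS classification (2020):} 14G22, 20E42, 14G35, 51E24.}
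\vspace{0.3cm}
\hrule

\tableofcontents

\section*{Introduction}

{\bf 1.} Let $k$ be a $p$-adic field. The Drinfel'd half-space of dimension $r$ over $k$ \cite{Dri} is a smooth analytic space which retracts onto the Bruhat-Tits building of $\mathrm{PGL}_{r+1}(k)$. By work of Mumford, Mustafin and Kurihara \cite{Mum,Mus,Kur}, its quotient by a torsion-free cocompact lattice is a projective variety with ample canonical bundle and semistable reduction. Thus the buildings of type $\wt{\mathrm A}_r$ govern the topology of certain algebraic varieties over $k$, as Hermitian symmetric spaces do over $\mathbb C$.

R\'emy, Thuillier and Werner \cite{RTW} realized the building of an arbitrary semisimple group inside its analytic flag varieties. One of their motivations is Berkovich's question \cite[5.5.2]{Ber90} whether the half-spaces have counterparts for groups of other types. Varshavsky also asked for further examples with algebraic quotients \cite[Introduction]{Var}. The candidates studied so far are open subsets of flag varieties, notably those of van der Put and Voskuil \cite{PV} and the period domains of Rapoport and Zink \cite{RZ}; see \cite{SZ} for the relation between the latter and the maps of \cite{RTW}. The difficulty is to obtain quotients which are both compact and algebraic. To our knowledge, no smooth projective variety over a $p$-adic field was known to have the homotopy type of a compact quotient of an irreducible Bruhat-Tits building of dimension at least $2$, outside type $\wt{\mathrm A}$.

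\vspace{3pt}
{\bf 2.} We produce such varieties in every dimension. Let $G$ be the projective unitary group of a Hermitian space of dimension $2r+1$ over the unramified quadratic extension of $\Q_p$. Its building $\cB(G,\Q_p)$ has dimension $r$, and is of type $\wt{\mathrm C}_r$ if $r\geqslant2$.

\begin{ThmA}
Let $r\geqslant 1$, and let $p$ be a prime larger than a constant depending only on $r$. There exist a torsion-free cocompact lattice $\Gamma$ in $G(\Q_p)$, a finite extension $K$ of $\Q_p$ and a smooth, projective, geometrically connected $K$-variety $Y$ of dimension $r$ with the following properties.
\begin{itemize}
\item[(i)] The canonical bundle of $Y$ is ample, and $Y$ has a projective strictly semistable model over $K^\circ$.
\item[(ii)] The fundamental group of the Berkovich space $Y^\an$ is $\Gamma$. If $\Omega$ denotes its universal covering, there is a $\Gamma$-equivariant closed embedding
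$$\vartheta:\cB(G,\Q_p)\longrightarrow\Omega$$
whose image is a $\Gamma$-equivariant strong deformation retract of $\Omega$. In particular $\Omega$ is contractible. The same holds after any non-Archimedean extension of $K$.
\item[(iii)] The space $\Omega$ is the generic fibre of a formal $K^\circ$-scheme whose special fibre is stratified by Deligne-Lusztig varieties. The strata are indexed by the vertices of $\cB(G,\Q_p)$, and their incidences are those of the building.
\end{itemize}
\end{ThmA}

The theorem answers the question above for this series of groups as far as the topology of $\Omega$, its reduction and the algebraicity of its quotient are concerned. It falls short of a full analogue in one respect: we construct an action of $\Gamma$ on $\Omega$, and not an action of all of $G(\Q_p)$. We make no claim about other groups or about small primes.

\vspace{3pt}
{\bf 3.} We look for $Y$ inside a Shimura variety with \emph{good} reduction. Let $\cS$ be a connected compact unitary Shimura variety of signature $(1,2r)$ at an inert prime $p$, with special fibre $S$ and tautological line bundle $\omega$ (see 2.1). By Vollaard and Wedhorn \cite{Vol,VW}, the supersingular locus $Z\subset S$ has dimension $r$, and its stratification is described by a quotient $\Gamma\backslash\cB(G,\Q_p)$. Our varieties are smoothings of $Z$.

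\begin{ThmB}
Assume $p$ large with respect to $r$, and put $d_j=p^{2j}-1$.
\begin{itemize}
\item[(i)] The reduced scheme $Z$ is the complete intersection of $r$ sections $h_j\in H^0(S,\omega^{d_j})$, $1\leqslant j\leqslant r$.
\item[(ii)] Let $s_j\in H^0(S,\omega^{d_j})$ be general sections. The $h_j$ and $s_j$ lift to sections $\wt h_j$ and $\wt s_j$ on $\cS$. For suitable integers $a_1>\dots>a_r>0$ and every large $N$, the equations
$$\wt h_j=p^{a_j/N}\,\wt s_j\qquad(1\leqslant j\leqslant r)$$
define a subvariety $Y$ of the generic fibre of $\cS$ which satisfies Theorem 1.
\end{itemize}
\end{ThmB}

The singularities of $Z$ are much worse than normal crossings, and each of them might contribute to the topology of a smoothing. Moreover, if $r\geqslant2$, the sections $s_j$ necessarily vanish somewhere on the singular locus. We proceed in three steps.

\begin{itemize}
\item[Step 1:] we identify the Hasse invariants $h_j$, \'etale locally, with the forms $\sum_a x_a^{p^{2j-1}+1}$. This yields a simultaneous resolution of the schemes they cut out (Prop. \ref{prop.chart} and \ref{prop.resolution}).
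\item[Step 2:] we construct a semistable model of the variety $h_j=t^{a_j}s_j$ in equal characteristic, and we retract its dual complex onto $\Gamma\backslash\cB(G,\Q_p)$ (Prop. \ref{prop.model} and \ref{prop.retraction}).
\item[Step 3:] we transport this model to a very ramified $p$-adic field (Prop. A.1). Only the equations have to be lifted, and not the resolution of Step 1.
\end{itemize}

\vspace{3pt}
{\bf 4.} Several ingredients have predecessors. Hasse invariants on closed Ekedahl-Oort strata exist in great generality \cite{Box,GK}, and it is shown in \cite{VW} that $Z$ is \emph{locally} a complete intersection. Our local equations are the unitary counterpart of those of Ogus for K3 surfaces \cite{Ogu}, and the semilinear algebra behind them is that of $q$-bic forms \cite{Che}. The blow-ups follow the pattern of \cite{DP}, which also appears in the reduction of the Drinfel'd half-space \cite{Ito}. Step 3 is an instance of the principle of close local fields \cite{Del}.

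\vspace{3pt}
{\bf Conventions.} The prime $p$ is odd and $\F$ is an algebraic closure of $\F_p$. Analytic spaces are those of \cite{Ber90}, and $K^\circ$ is the valuation ring of $K$. A scheme of finite type over a discrete valuation ring with perfect residue field is \emph{strictly semistable} if it is flat and regular, and if its special fibre is a reduced divisor with simple normal crossings. The ideal of a closed subscheme $W$ is written $\cI(W)$.

\vspace{3pt}
{\bf Structure of the paper.} Section 1 studies the local equations and their blow-ups. Section 2 applies this to Shimura varieties. Section 3 constructs the smoothing in characteristic $p$ and computes its dual complex. Section 4 completes the proof of both theorems, using a transfer statement proved in the appendix.

\section{Hermitian singularities}

All schemes in this section are defined over $\F$. We introduce a class of flags of subschemes and show that it is stable under blowing up the most singular points.

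\subsection{The forms $q_j$}

\noindent\textbf{(1.1.1)} Let $V=\F^{2k}$. We put $\beta(x,y)=\sum_a x_ay_a^p$ and let $\varphi:V\to V$ raise all coordinates to the power $p^2$. A subspace is \emph{rational} if it is stable under $\varphi$, i.e., defined over $\F_{p^2}$. On $\F_{p^2}^{2k}$, the form $\beta$ is the non-degenerate Hermitian form, unique up to isomorphism. Let $\cU(V)$ be the set of rational totally isotropic subspaces. Its maximal elements have dimension $k$, and each of its elements is an intersection of maximal ones. For $j\geqslant1$, we set
$$q_j(x)=\beta(x,\varphi^{j-1}x)=\sum_a x_a^{p^{2j-1}+1}.$$
We have $dq_j=\beta(dx,\varphi^{j-1}x)$ and
\begin{equation}\label{eq.gram}
\beta(\varphi^ax,\varphi^bx)=
\begin{cases}
q_{b-a+1}(x)^{p^{2a}}&\text{if }a\leqslant b,\\
q_{a-b}(x)^{p^{2b+1}}&\text{if }a>b.
\end{cases}
\end{equation}

\begin{Lemma}\label{lemma.cones}
For $0\leqslant j\leqslant k$, let $Q_j\subset V$ be the cone defined by $q_1,\dots,q_j$.
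\begin{itemize}
\item[(i)] As a set, $Q_k$ is the union of the subspaces $U\in\cU(V)$.
\item[(ii)] The cone $Q_j$ has codimension $j$. The differentials $dq_1,\dots,dq_j$ are independent at each point of $Q_j$ which lies in no $U\in\cU(V)$ of dimension $<j$.
\item[(iii)] If $j<k$, the projectivization of $Q_j$ is irreducible.
\end{itemize}
\end{Lemma}

\begin{proof}
For $x\in Q_j$, the span $U$ of $x,\varphi x,\dots,\varphi^{j-1}x$ is totally isotropic by \eqref{eq.gram}. If $\dim U=j$, the differentials are independent at $x$. If $\dim U<j$, then $U$ is rational. If $\dim U=j=k$, then $\beta(\varphi^kx,U)=0$ by \eqref{eq.gram}, hence $\varphi^kx\in U$ and $U$ is again rational. Conversely, all the $q_j$ vanish on each member of $\cU(V)$. This proves (i). In particular the cone $Q_k$ has codimension $k$, so $q_1,\dots,q_k$ is a regular sequence, and (ii) follows.

For $j<k$, the projectivization of $Q_j$ is a complete intersection of dimension $2k-1-j\geqslant k$, hence is connected. It is smooth outside a subset of dimension at most $j-2$, hence normal.
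\end{proof}

\noindent\textbf{(1.1.2)} Away from the origin, the same equations reappear in fewer variables.

\begin{Lemma}\label{lemma.reduction}
Let $x_0\in Q_k$, let $U$ be the smallest rational subspace containing $x_0$, and put $l=\dim U$. Choose a rational decomposition $V=U\oplus U'\oplus V'$, where $U'$ is totally isotropic and $V'=(U\oplus U')^\perp$. Let $u:V\to U$ be the projection. There is a morphism $x'$ from a neighbourhood of $x_0$ to $V'$, vanishing at $x_0$, such that:
\begin{itemize}
\item[(i)] $(u,q_1,\dots,q_l,x')$ is a system of \'etale coordinates at $x_0$;
\item[(ii)] for $0\leqslant i\leqslant k-l$, we have near $x_0$ an equality of ideals
$$(q_1,\dots,q_{l+i})=(q_1,\dots,q_l,q_1(x'),\dots,q_i(x')).$$
\end{itemize}
\end{Lemma}

\begin{proof}
We may assume $l\geqslant1$. The vectors $x_0,\dots,\varphi^{l-1}x_0$ form a basis of $U$. Hence there are unique regular functions $c_0,\dots,c_l$ near $x_0$, with $c_l=1$, such that
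$$w=\sum_{a=0}^l c_a\,\varphi^ax$$
takes values in $U'\oplus V'$. We have $w(x_0)=0$. Moreover $c_0(x_0)\neq0$, because $\varphi x_0,\dots,\varphi^lx_0$ is also a basis of $U$. Let $x'$ be the component of $w$ in $V'$.

Since $d\varphi=0$, the differential of $w$ at $x_0$ is $c_0(x_0)$ times the projection onto $U'\oplus V'$. The differentials $dq_1,\dots,dq_l$ at $x_0$ vanish on $U\oplus V'$ and form a basis of the dual of $U'$. This gives (i).

The subspace $U'$ is rational, totally isotropic and orthogonal to $V'$. Therefore, for $i\geqslant1$,
$$q_i(x')=q_i(w)=\sum_{a,b=0}^l c_a\,c_b^{p^{2i-1}}\,\beta(\varphi^ax,\varphi^{b+i-1}x).$$
By \eqref{eq.gram}, the term $(a,b)=(0,l)$ equals $c_0q_{l+i}$, and all other terms belong to $(q_1,\dots,q_{l+i-1})$. Assertion (ii) follows by induction on $i$.
\end{proof}

\subsection{Standard flags}

\noindent\textbf{(1.2.1)} We fix an integer $r\geqslant1$.

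\begin{Def}\label{def.standard}
Let $T$ be a smooth variety and $E\subset T$ a divisor with simple normal crossings. A flag of closed subschemes $T=W_0\supset W_1\supset\dots\supset W_r$ is \emph{standard} with respect to $E$ if the following conditions hold.
\begin{itemize}
\item[(a)] Outside $W_r$, each $W_j$ is smooth of codimension $j$ and transverse to the strata of $E$.
\item[(b)] Each closed point of $W_r$ has an \'etale neighbourhood with an \'etale map
$$(z,y,x)\ \text{ to }\ \A^d\times\A^m\times V,\qquad 0\leqslant m\leqslant r,\quad\dim V=2(r-m),$$
sending the point to the origin, such that $E$ is defined by a product of some of the coordinates $z$, and $W_j$ is defined by the first $j$ functions in the list
\begin{equation}\label{eq.list}
y_1,\dots,y_m,\ q_1(x),\dots,q_{r-m}(x).
\end{equation}
\end{itemize}
\end{Def}

In a chart (b), the intersections of branches of $W_r$ are the subvarieties $\{y=0,\ x\in U\}$ with $U\in\cU(V)$. The integer $m$ is determined by the number of branches; we call it the \emph{type} of the point. By Lemma \ref{lemma.reduction}, a point $(z,0,x)$ of $W_r$ has type $m+\dim U$, where $U$ is the smallest rational subspace containing $x$.

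The degree of the $j$-th function in \eqref{eq.list} is
$$\alpha_{jm}=\begin{cases}1&\text{if }j\leqslant m,\\ p^{2(j-m)-1}+1&\text{if }j>m.\end{cases}$$
We will use two properties of these numbers:
\begin{equation}\label{eq.alpha}
1\leqslant\alpha_{1m}\leqslant\alpha_{2m}\leqslant\dots\leqslant\alpha_{rm},\qquad \alpha_{jm}\equiv1\pmod p.
\end{equation}

\noindent\textbf{(1.2.2)} Consider a standard flag without points of type $<m$, where $m<r$. The points of type $m$ form a smooth closed subvariety transverse to $E$, given by $y=x=0$ in the charts. Let $T'$ be the blow-up of $T$ along it, $F$ the exceptional divisor, and $W'_j$ the strict transform of $W_j$.

\begin{Prop}\label{prop.blowup}
The flag $(W'_j)$ is standard with respect to the sum of $F$ and the pull-back of $E$. It has no point of type $\leqslant m$, and
$$\cI(W_j)\,\cO_{T'}=\sum_{i=1}^j\cO_{T'}(-\alpha_{im}F)\,\cI(W'_i).$$
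\end{Prop}

\begin{proof}
We work in a chart (b) and write $g_1,\dots,g_r$ for the forms \eqref{eq.list} on $\A^m\times V$. The blow-up is covered by the open sets $\A^d\times\A^1\times\{\ell=1\}$, where $\ell$ is a non-zero linear form on $\A^m\times V$, the projection being $(z,e,v)\mapsto(z,ev)$. The form $g_j$ pulls back to $e^{\alpha_{jm}}g_j(v)$. The scheme defined by $g_1(v),\dots,g_j(v)$ is a product with the $e$-line, so it is the strict transform $W'_j$. This gives the formula.

Since $\{\ell\neq0\}\simeq\mathbb G_m\times\{\ell=1\}$, condition (a) follows from Lemma \ref{lemma.cones}. A point of $W'_r\cap F$ is represented by a vector $(0,x_0)$ with $x_0\in Q_{r-m}$ and $x_0\neq0$. Apply Lemma \ref{lemma.reduction} to $x_0$, and take for $\ell$ a linear coordinate of $u$ equal to $1$ at $x_0$. We obtain a chart (b) of type $m+l$ as follows: add $e$ and the other coordinates of $u$ to the coordinates $z$, add $q_1,\dots,q_l$ to the coordinates $y$, and replace $x$ by $x'$.
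\end{proof}

At the point just considered, the intersections of branches of $W'_r$ are the strict transforms of the subvarieties $\{y=0,\ x\in U\}$ with $x_0\in U\in\cU(V)$. In particular, for $m'>m$, the locus of points of type $\leqslant m'$ in $T'$ is the strict transform of the corresponding locus in $T$.

\section{The supersingular locus as a complete intersection}

We now show that the supersingular locus is the last term of a standard flag cut out by global sections. From here on $n=2r+1$ and $p>2r$.

\subsection{Reminder on unitary Shimura varieties}

\noindent\textbf{(2.1.1)} Choose an imaginary quadratic field in which $p$ is inert, and a central division algebra $\mathbf B$ of degree $n$ over it, split at $p$ and equipped with a positive involution. As $n$ is odd, the $\mathbf B$-module of rank one carries a PEL datum of signature $(1,n-1)$ which is unramified at $p$ \cite[\S2]{Clo}. For a small level away from $p$, the associated moduli space of abelian schemes is smooth of relative dimension $2r$ over $\mathbb Z_{p^2}$. It is projective because $\mathbf B$ is a division algebra \cite[\S5]{Kot}. We let $\cS$ be a connected component of its base change to the Witt ring of $\F$, and $S$ the special fibre of $\cS$. The universal abelian scheme $A$ has relative dimension $n^2$.

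By Morita equivalence, the first de Rham cohomology of $A$ is a sum of $n$ copies of $H\oplus H^\vee$. Here $H$ is a vector bundle of rank $n$ with a connection $\nabla$, and the duality comes from the polarization. The Hodge filtration is given by a line subbundle $\omega\subset H$ and its annihilator $\omega^\perp\subset H^\vee$. The Kodaira-Spencer map identifies the tangent bundle with $\mathrm{Hom}(\omega,H/\omega)$.

Over $S$, Frobenius induces horizontal maps $H^{(p)}\to H^\vee$ and $(H^\vee)^{(p)}\to H$, with kernels $\omega^{(p)}$ and $(\omega^\perp)^{(p)}$. The image of the second one is a horizontal line subbundle $C\simeq\omega^{-p}$ of $H$, and the image of the first one is $C^\perp$. We view the first map as a form $\beta(x,y)$ on $H$, linear in $x$ and $p$-linear in $y$. It induces a perfect pairing
\begin{equation}\label{eq.pairing}
H/C\times(H/\omega)^{(p)}\longrightarrow\cO_S,
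\end{equation}
and horizontality reads $d\beta(x,y)=\beta(\nabla x,y)$.

\begin{Lemma}\label{lemma.positivity}
\begin{itemize}
\item[(i)] The bundle $\omega$ is ample on $S$, and the canonical bundle of $S$ is numerically equivalent to $\omega^n$.
\item[(ii)] We have $H^i(S,\omega^d)=0$ for $i>0$ and $d>n$.
\item[(iii)] There is a constant $d(r)$, depending only on $r$, such that $\omega^d$ is very ample on $S$ for $d\geqslant d(r)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Taking determinants in \eqref{eq.pairing} gives $(\det H)^{p+1}\simeq C\otimes\omega^p\simeq\cO_S$. Hence the canonical bundle is numerically equivalent to $\omega^n$. Likewise the determinant $\lambda$ of the Hodge bundle of $A$, which is ample, is numerically equivalent to $\omega^{2n}$.

(ii) The variety $S$ lifts to the Witt ring and has dimension $<p$, so Kodaira vanishing holds on it \cite[Cor. 2.8]{DI}.

(iii) By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization. Some power $c$ of the Hodge line bundle is globally generated on the moduli stack over $\mathbb Z$ of principally polarized abelian varieties of dimension $8n^2$ \cite[V.2]{FC}. Thus $L=\lambda^{8c}$ is ample and globally generated, and $c$ depends only on $r$. By \cite[Th. 1.1]{Kee}, valid in any characteristic, the tensor product of the canonical bundle, of $L^{\dim S+1}$ and of any ample line bundle is very ample. We may therefore take $d(r)=16n^2c+n+1$.
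\end{proof}

The condition on $p$ in Theorems 1 and 2 is $p^2-1\geqslant d(r)$. We assume it from now on.

\vspace{0.2cm}
\noindent\textbf{(2.1.2)} We recall the structure of the supersingular locus from \cite{Vol} and \cite[Theorems A and B, Corollary C]{VW}. Let $\cN$ be the reduced scheme underlying a connected component of the Rapoport-Zink space. The vertices $\Lambda$ of $\cB(G,\Q_p)$ are certain lattices in a Hermitian space, and the simplices are the chains of such lattices. Each vertex has a type $t(\Lambda)\in\{0,\dots,r\}$. The vertices containing $\Lambda$ correspond to the totally isotropic subspaces of a non-degenerate Hermitian space of dimension $2(r-t(\Lambda))$ over $\F_{p^2}$.

The scheme $\cN$ is the union of smooth irreducible projective subvarieties $\cN_\Lambda$ of dimension $t(\Lambda)$, which are closures of Deligne-Lusztig varieties. We have $\cN_\Lambda\subset\cN_{\Lambda'}$ if and only if $\Lambda\subset\Lambda'$. The intersection $\cN_\Lambda\cap\cN_{\Lambda'}$ is $\cN_{\Lambda\cap\Lambda'}$ if $\Lambda\cap\Lambda'$ is a vertex, and is empty otherwise.

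By \cite[Th. 6.30]{RZ}, each connected component of the supersingular locus is a quotient $\Gamma\backslash\cN$, where $\Gamma$ is a cocompact lattice in $G(\Q_p)$. We take the level so small that these lattices are torsion-free and that their non-trivial elements move each vertex by a combinatorial distance at least $5$. Then $\Delta=\Gamma\backslash\cB(G,\Q_p)$ is a simplicial complex, the map $\cN\to\Gamma\backslash\cN$ is a local isomorphism, and each $\cN_\Lambda$ embeds in the quotient.

Finally, we need the Ekedahl-Oort stratification, given by the isomorphism class of $A[p]$ with its additional structure. By \cite{BW}, the strata are equidimensional, there is exactly one in each dimension $0,\dots,2r$, and the supersingular locus is a union of strata.

\subsection{Hasse invariants}

\noindent\textbf{(2.2.1)} We define closed subschemes $S=W_0\supset W_1\supset\dots\supset W_r$ by induction. Work locally, with generators $e$ of $\omega$ and $c_0$ of $C$. Suppose that $W_j$ and sections $c_0,\dots,c_j$ of $H$ over $W_j$ have been defined. Put
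$$h_{j+1}=\beta(e,c_j),$$
and let $W_{j+1}\subset W_j$ be its zero scheme. Over $W_{j+1}$, the linear form $\beta(\cdot,c_j)$ vanishes on $\omega$. By \eqref{eq.pairing} there is a section $c_{j+1}$, unique modulo $C$, such that
\begin{equation}\label{eq.recursion}
\beta(c_{j+1},v)=\beta(v,c_j)^p\quad\text{for all }v.
\end{equation}

By induction, $c_j$ is well defined modulo $c_0,\dots,c_{j-1}$. Indeed, adding $\sum_{i<j}\mu_ic_i$ to $c_j$ adds $\sum_{i<j}\mu_i^{p^2}c_{i+1}$ to $c_{j+1}$, and it does not change $h_{j+1}$ on $W_j$. Multiplying $e$ and $c_0$ by units $\mu$ and $\nu$ multiplies $h_{j+1}$ by $\mu\nu^{p^{2j+1}}$. Hence the $W_j$ are globally defined, and $h_j$ is a section over $W_{j-1}$ of
$$\omega^{-1}\otimes C^{-p^{2j-1}}\simeq\omega^{d_j},\qquad d_j=p^{2j}-1.$$

\begin{Prop}\label{prop.chart}
Each closed point of $S$ has an \'etale neighbourhood with an \'etale map $x$ to $\A^{2r}$, such that $W_j$ is defined by $q_1(x),\dots,q_j(x)$ for all $j$. Consequently $(W_j)$ is a standard flag with respect to the empty divisor.
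\end{Prop}

\begin{proof}
Let $s$ be the point. Choose $c_0$ with $\nabla c_0(s)=0$. Choose also $2r$ local sections of $H$, with vanishing covariant derivative at $s$, which span a common complement $H'$ of $\omega$ and $C$. By \eqref{eq.pairing}, their Gram matrix $M$ for $\beta$ is invertible, and $dM(s)=0$. By Lang's theorem, there is \'etale locally an invertible matrix $g$ with ${}^tg\,M\,g^{(p)}=1$. Differentiating gives $dg(s)=0$. We thus have a basis of $H'$ in which $\beta$ is the form of (1.1.1), and whose covariant derivative vanishes at $s$.

Normalize $e$ by $e=c_0+x$ with $x\in H'$, and view $x$ as a map to $\A^{2r}$. At $s$ we have $dx=\nabla e$. Through $H'\simeq H/\omega$, this is the Kodaira-Spencer isomorphism, so $x$ is \'etale at $s$.

Since $\beta(\cdot,e)=0$ and $\beta(c_0,\cdot)=0$, we have $\beta(\cdot,c_0)=\beta(\cdot,-x)$ and $\beta(e,\cdot)=\beta(x,\cdot)$. In particular $h_1=-q_1(x)$. We claim that we may take $c_j=-\varphi^jx$ for $j\geqslant1$, which gives $h_{j+1}=-q_{j+1}(x)$. By induction and \eqref{eq.recursion}, it suffices to check that
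$$\beta(\varphi^jx,v)=\beta(v,\varphi^{j-1}x)^p$$
over $W_j$. For $v\in H'$ this is an identity. For $v=e$, the left hand side is $0$ and the right hand side is $q_j(x)^p$, which vanishes on $W_j$.

The last assertion follows from Lemmas \ref{lemma.cones} and \ref{lemma.reduction}.
\end{proof}

\noindent\textbf{(2.2.2)} We can now prove Theorem 2 (i).

\begin{Prop}\label{prop.ci}
Each $h_j$ extends to a section of $\omega^{d_j}$ over $S$. The scheme $Z=W_r$ is reduced and connected, and it is the supersingular locus of $S$.
\end{Prop}

\begin{proof}
Suppose that $h_1,\dots,h_j$ have been extended. They define $W_j$, which has codimension $j$, so their Koszul complex resolves $\cI(W_j)$. After twisting by $\omega^{d_{j+1}}$, its terms are sums of bundles $\omega^d$ with
$$d\geqslant d_{j+1}-(d_1+\dots+d_j)\geqslant p^2-1>n.$$
Lemma \ref{lemma.positivity} (ii) gives $H^1(S,\cI(W_j)\otimes\omega^{d_{j+1}})=0$, so $h_{j+1}$ extends.

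Thus $Z$ is a complete intersection of ample divisors, of pure dimension $r\geqslant1$, and it is connected. It is smooth at its points of type $r$, which are dense, so it is reduced. By construction, whether a geometric point belongs to $Z$ depends only on its Ekedahl-Oort stratum. Hence both $Z$ and the supersingular locus are closed unions of strata of pure dimension $r$. By (2.1.2), each of them is the closure of the stratum of dimension $r$.
\end{proof}

We fix such extensions, still denoted by $h_j$, and write $Z=\Gamma\backslash\cN$. For a vertex $\Lambda$ of $\Delta$, let $Z_\Lambda\subset Z$ be the corresponding smooth subvariety. Let $Z_m$ be the union of the $Z_\Lambda$ with $t(\Lambda)=m$. We put $Z_m^\circ=Z_m-Z_{m-1}$ and $Z^\circ_\Lambda=Z_\Lambda\cap Z^\circ_{t(\Lambda)}$.

By (2.1.2), the germs of the $Z_\Lambda$ at a point of $Z$ are exactly the intersections of branches of $Z$. In a chart (b), they are therefore the subvarieties $\{y=0,\ x\in U\}$ with $U\in\cU(V)$. In particular, $Z_m^\circ$ is the set of points of type $m$.

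\subsection{Resolution}

\noindent\textbf{(2.3.1)} We blow up $Z_0$, then the strict transform of $Z_1$, and so on up to $Z_{r-1}$. Proposition \ref{prop.blowup} applies at each step. Let $f:\wt S\to S$ be the composite map and $\wt W_j$ the strict transform of $W_j$. For $0\leqslant m<r$, let $E_m\subset\wt S$ be the divisor created by blowing up $Z_m$, and put $E=\sum E_m$. Each centre is transverse to the earlier exceptional divisors, so $f^{-1}(Z_m)=E_0\cup\dots\cup E_m$.

The connected components $E_\Lambda$ of $E_m$ are indexed by the vertices of type $m$ of $\Delta$. Those of $\wt W_r$ are indexed by the vertices of type $r$, and we denote them by $E_\Lambda$ as well. For a simplex $\delta$ of $\Delta$, we set $E_\delta=\bigcap_{\Lambda\in\delta}E_\Lambda$. The \emph{type} of $\delta$ is the set of types of its vertices, and $\Lambda(\delta)$ denotes its smallest vertex.

For $\sigma\subset\{0,\dots,r-1\}$, let $E^\circ_\sigma$ be the set of points which lie in $E_m$ exactly for $m\in\sigma$. Given local equations $e_m$ of the $E_m$, we write $e^{\alpha_j}=\prod_me_m^{\alpha_{jm}}$. Sections of powers of $\omega$ are regarded locally as functions.

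\begin{Prop}\label{prop.resolution}
\begin{itemize}
\item[(i)] The divisor $E$ has simple normal crossings. Each $\wt W_j$ is smooth of codimension $j$ and transverse to the strata of $E$.
\item[(ii)] Near each point of $\wt S$ there are functions $y_j$ and $b_{ji}$ such that $\wt W_j$ is defined by $y_1,\dots,y_j$ and
$$h_j=e^{\alpha_j}y_j+\sum_{i<j}b_{ji}h_i.$$
\item[(iii)] Let $\sigma\neq\varnothing$, $m=\min\sigma$ and $0\leqslant i\leqslant r$. Then $f$ induces a smooth morphism $E_\sigma^\circ\cap\wt W_i\to Z_m^\circ$. The source is the disjoint union of the pieces $E_\sigma^\circ\cap\wt W_i\cap E_\delta$, where $\delta$ runs over the simplices of type $\sigma$ if $i<r$, and of type $\sigma\cup\{r\}$ if $i=r$. The piece indexed by $\delta$ maps onto $Z^\circ_{\Lambda(\delta)}$ with irreducible fibres.
\end{itemize}
\end{Prop}

\begin{proof}
(i) The flag $(\wt W_j)$ is standard with respect to $E$, and all points of $\wt W_r$ have type $r$.

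(ii) Choose functions $y_j$ defining the flag $(\wt W_j)$. Iterating the formula of Proposition \ref{prop.blowup}, and using that $\alpha_{jm}$ is non-decreasing in $j$, we get
$$(h_1,\dots,h_j)=(e^{\alpha_1}y_1,\dots,e^{\alpha_j}y_j)$$
for all $j$. So $h_j$ and $e^{\alpha_j}y_j$ generate the same ideal modulo $h_1,\dots,h_{j-1}$. Two generators of a principal ideal in a local ring differ by a unit, which we absorb in $y_j$.

(iii) Consider the stage at which the strict transform of $Z_m$ is blown up, and a chart (b) at any point of this centre. All subsequent blow-ups come from the factor $\A^m\times V$. Let $\Phi(\sigma,i)$ be the set of points over the origin of this factor which belong to $\wt W_i$ and which lie in $E_{m'}$, for $m'\geqslant m$, exactly when $m'\in\sigma$. Over the centre, the locus defined by the same conditions is \'etale locally the product of the centre and $\Phi(\sigma,i)$. By (i), it is therefore smooth over the centre.

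The vertices of $\Delta$ relevant to the chart correspond to the elements of $\cU(V)$. We must show that $\Phi(\sigma,i)$ consists of one non-empty irreducible piece for each flag in $\cU(V)$ of the required type. We argue by induction on the cardinality of $\sigma$. Put $k=r-m$, and let $\mathbb P(U)^\circ$ be the complement of the proper rational subspaces in $\mathbb P(U)$.

If $\sigma=\{m\}$, then $\Phi(\sigma,i)$ is obtained from the subscheme of $\mathbb P(\A^m\times V)$ defined by the first $i$ forms \eqref{eq.list}, by removing the $\mathbb P(U)$ with $U\in\cU(V)$ and $\dim U<k$. For $i<r$, this subscheme is irreducible of dimension at least $k$ (Lemma \ref{lemma.cones}), and we get a single piece. For $i=r$, we get the disjoint union of the $\mathbb P(U)^\circ$ with $\dim U=k$.

Otherwise, let $m'$ be the second element of $\sigma$. Then $\Phi(\sigma,i)$ maps smoothly to the disjoint union of the $\mathbb P(U)^\circ$ with $\dim U=m'-m$. The fibres are copies of $\Phi(\sigma-\{m\},i)$. By induction and the end of (1.2.2), the pieces of a fibre over $\mathbb P(U)^\circ$ are indexed by the flags which continue $U$. Each flag thus gives a variety which is smooth over some $\mathbb P(U)^\circ$ with non-empty irreducible fibres, and such a variety is irreducible.
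\end{proof}

\section{A semistable smoothing in characteristic $p$}

In this section we deform the equations of $Z$ over $\F[[t]]$. On $\wt S$ they become binomial, so a toroidal modification suffices to reach a semistable model.

\subsection{The equations}

\noindent\textbf{(3.1.1)} The bundles $\omega^{d_j}$ are very ample. By Bertini's theorem, general sections $s_j\in H^0(S,\omega^{d_j})$ satisfy the following condition:

\begin{itemize}
\item[$(*)$] for each vertex $\Lambda$ and each $J\subset\{1,\dots,r\}$, the subscheme $Z_{\Lambda,J}$ of $Z_\Lambda$ defined by the $s_j$ with $j\in J$ is empty or smooth of pure codimension $|J|$.
\end{itemize}

\noindent We fix such sections. Note that $s_1,\dots,s_r$ have no common zero on $Z_{r-1}$, and that each component of $Z_{\Lambda,J}$ meets $Z_\Lambda^\circ$.

Given integers $a_1>\dots>a_r>0$, let $\cX^\flat$ be the closed subscheme of $S\times\Spec\F[[t]]$ defined by
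$$h_j=t^{a_j}s_j\qquad(1\leqslant j\leqslant r).$$
Its special fibre is the complete intersection $Z$, so it is flat over $\F[[t]]$. Its generic fibre $Y^\flat$ does not meet $Z_{r-1}$. We may thus regard $Y^\flat$ as a closed subscheme of $(\wt S-E)\otimes\F((t))$.

\vspace{0.2cm}
\noindent\textbf{(3.1.2)} For $\xi=(\xi_0,\dots,\xi_{r-1})\in\mathbb R^r$, put $\alpha_j(\xi)=\sum_m\alpha_{jm}\xi_m$. Consider the simplex
$$P=\{\xi\in\mathbb R_{\geqslant0}^r\ ;\ \alpha_1(\xi)\leqslant a_1\},$$
subdivided by the hyperplanes $\alpha_j=a_j$. By the theorem of Knudsen, Mumford and Waterman \cite[Ch. III, Th. 4.1]{KKMS}, after multiplying all $a_j$ by a common positive integer, this subdivision is refined by a projective triangulation of $P$ into unimodular lattice simplices. We fix such integers $a_j$ and such a triangulation.

To $\xi\in P$ we attach
$$\sigma(\xi)=\{m\ ;\ \xi_m>0\},\quad i(\xi)=\#\{j\ ;\ \alpha_j(\xi)<a_j\},\quad J(\xi)=\{j\ ;\ \alpha_j(\xi)>a_j\}.$$
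These data are constant on each open simplex $\tau$ of the triangulation. By \eqref{eq.alpha}, the sequence $\alpha_j(\xi)-a_j$ is strictly increasing in $j$. It is therefore negative exactly for $j\leqslant i(\xi)$, and it can vanish only for $j=i(\xi)+1$. If it does, we say that $\tau$ \emph{lies on a wall}.

The cones over the simplices $\tau\times\{1\}$ define a smooth toric variety over $\A^r\times\A^1$. We pull it back, locally on $\wt S\times\Spec\F[[t]]$, along $(e_0,\dots,e_{r-1},t)$. By equivariance under the torus, the result does not depend on the equations $e_m$, and we obtain a morphism
$$\cT\longrightarrow\wt S\times\Spec\F[[t]].$$
The usual dictionary of toroidal embeddings \cite[Ch. I and II]{KKMS} gives the following facts.
\begin{itemize}
\item The scheme $\cT$ is strictly semistable, with generic fibre $(\wt S-E)\otimes\F((t))$. It carries a divisor supported on its special fibre which is ample relative to $\wt S\times\Spec\F[[t]]$.
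\item The special fibre is the disjoint union of strata $\cT_\tau$. With $\sigma=\sigma(\tau)$, the stratum $\cT_\tau$ is a torsor over $E_\sigma^\circ$ under a split torus, whose characters are the integral affine functions on $\mathbb R^\sigma$ vanishing on $\tau$.
\item Near $\cT_\tau$, the function $u_j=e^{\alpha_j}t^{-a_j}$ is a unit if $\alpha_j=a_j$ on $\tau$. It is regular and vanishes on $\cT_\tau$ if $\alpha_j>a_j$ on $\tau$. The same holds for $u_j^{-1}$ if $\alpha_j<a_j$ on $\tau$.
\end{itemize}

\subsection{The model and its strata}

\noindent\textbf{(3.2.1)} Let $\cY^\flat$ be the schematic closure of $Y^\flat$ in $\cT$.

\begin{Prop}\label{prop.model}
The scheme $\cY^\flat$ is transverse to the strata $\cT_\tau$. It is projective and strictly semistable over $\F[[t]]$, and it is the blow-up of $\cX^\flat$ along an ideal containing a power of $t$.
\end{Prop}

\begin{proof}
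\emph{First step: transversality.} By Proposition \ref{prop.resolution} (ii), the equations of $Y^\flat$ are locally equivalent to
$$e^{\alpha_j}y_j=t^{a_j}s'_j,\qquad\text{where}\quad s'_j=s_j-\sum_{l<j}b_{jl}\,t^{a_l-a_j}s_l\equiv s_j\pmod t.$$
Fix $\tau$, with its data $\sigma,i,J$. Near $\cT_\tau$, consider the $r$ regular functions
$$y_j-u_j^{-1}s'_j\quad(j\leqslant i),\qquad u_jy_j-s'_j\quad(j>i),$$
which define $Y^\flat$ on the generic fibre. Their restrictions to $\cT_\tau$ are, up to sign,
\begin{equation}\label{eq.stratum}
y_1,\dots,y_i,\qquad s_j\ \ (j\in J),
\end{equation}
together with
\begin{equation}\label{eq.wall}
u_{i+1}y_{i+1}-s_{i+1}
\end{equation}
if $\tau$ lies on a wall. We claim that these restrictions have independent differentials at each common zero.

If $\sigma=\varnothing$, then $i=r$ and the claim is Proposition \ref{prop.resolution} (i). Otherwise, put $m=\min\sigma$ and consider the smooth maps $\cT_\tau\to E^\circ_\sigma\to Z_m^\circ$. The $ds_j$ with $j\in J$ are independent on $Z_m^\circ$ by $(*)$. The $dy_j$ with $j\leqslant i$ are independent along the fibres of the second map by Proposition \ref{prop.resolution} (iii). This handles \eqref{eq.stratum}.

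Suppose that $\tau$ lies on a wall. At a zero where $y_{i+1}=0$, the differential of \eqref{eq.wall} is $u_{i+1}dy_{i+1}-ds_{i+1}$, and the same argument applies with $\wt W_{i+1}$ in place of $\wt W_i$. At a zero where $y_{i+1}\neq0$, we restrict to the fibre of the first map. The functions \eqref{eq.stratum} are constant on it. The function $u_{i+1}$ is proportional to a character, which is not divisible by $p$ in view of \eqref{eq.alpha}. Hence \eqref{eq.wall} has non-zero differential along this fibre, and the claim is proved.

Along $\cT_\tau$, our $r$ functions therefore define a strictly semistable subscheme transverse to the stratum. Being flat, it coincides there with $\cY^\flat$.

\emph{Second step: properness.} Since $Y^\flat$ is proper and dense in $\cY^\flat$, it suffices to extend to $\cT$ each point of $Y^\flat$ with values in a discretely valued extension of $\F((t))$. Normalize the valuation by $v(t)=1$. The point extends to $\wt S$; put $\xi_m=v(e_m)$. It extends to $\cT$ if and only if $\xi\in P$.

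Suppose that $\alpha_1(\xi)>a_1$. Then $\xi\neq0$, so the point specializes in $S$ to a point of $Z_{r-1}$. Each $h_j$ is divisible by $e^{\alpha_1}$, so $v(h_j)>a_1\geqslant a_j$, and thus $v(s_j)>0$. All the $s_j$ then vanish at a point of $Z_{r-1}$, which contradicts $(*)$.

\emph{Third step.} The morphism $\pi:\cY^\flat\to\cX^\flat$ is proper, and is an isomorphism on generic fibres. Some divisor supported on $E$ is ample relative to $f$, and $E$ pulls back to a divisor supported on the special fibre of $\cT$. Hence there is a $\pi$-ample line bundle $\cO(-B)$ with $B$ supported on the special fibre. After adding to $B$ a large multiple of this fibre, the sheaves $\pi_*\cO(-lB)$ for $l\geqslant1$ are ideals of $\cO_{\cX^\flat}$ containing a power of $t$. For large $l$, the blow-up of $\pi_*\cO(-lB)$ is $\cY^\flat$.
\end{proof}

\noindent\textbf{(3.2.2)} Let $\tau$ be an open simplex of $P$, with its data $\sigma,i,J$. A \emph{label} for $\tau$ is a pair $(\delta,c)$, where:
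\begin{itemize}
\item $\delta$ is a simplex of $\Delta$, of type $\sigma$ if $i<r$ and of type $\sigma\cup\{r\}$ if $i=r$;
\item $c$ is a connected component of $Z_{\Lambda(\delta),J}$.
\end{itemize}

\begin{Prop}\label{prop.strata}
The connected components of $\cY^\flat\cap\cT_\tau$ are in bijection with the labels for $\tau$. The component with label $(\delta,c)$ is the one whose image in $\wt S$ lies in $E_\delta\cap f^{-1}(c)$. It dominates $c$.
\end{Prop}

\begin{proof}
If $\sigma=\varnothing$, then $\cY^\flat\cap\cT_\tau=Z_r^\circ$ and the assertion is clear. Assume $\sigma\neq\varnothing$, and let $M\subset E_\sigma^\circ$ be the smooth subscheme defined by \eqref{eq.stratum}. By Proposition \ref{prop.resolution} (iii), its components $M_{\delta,c}$ are indexed by the labels, and $M_{\delta,c}$ dominates $c$. If $\tau$ lies on no wall, then $\cY^\flat\cap\cT_\tau$ is a torus torsor over $M$, and we are done.

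If $\tau$ lies on a wall, put $j=i+1$. Then $\cY^\flat\cap\cT_\tau$ is the divisor $u_jy_j=s_j$ in this torsor. It contains a whole fibre only over the locus $y_j=s_j=0$, which has codimension at least $2$ in $M$. Hence each of its components dominates some $M_{\delta,c}$. It remains to see that its fibre over the generic point of $M_{\delta,c}$ is non-empty and irreducible.

Apply Proposition \ref{prop.resolution} (iii) to $\wt W_j$; if $j=r$, use that $\delta$ can be extended by a vertex of type $r$. We find that the smooth divisor $M_{\delta,c}\cap\wt W_j$ has a component dominating $c$. At its generic point, $y_j$ is a uniformizer of $M_{\delta,c}$, and $s_j$ is a unit by $(*)$. Trivialize the torsor near this point, and write $u_j=\varepsilon\chi^{-g}$, where $\varepsilon$ is a unit on the base, $\chi$ is a primitive character and $g\geqslant1$. The equation becomes
$$\chi^g=\varepsilon\,y_j/s_j,$$
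which is irreducible by Eisenstein's criterion.
\end{proof}

\subsection{The dual complex}

\noindent\textbf{(3.3.1)} Let $D$ be the dual complex of the special fibre of $\cY^\flat$. By Propositions \ref{prop.model} and \ref{prop.strata}, it maps simplicially to $P$, with one simplex above $\tau$ for each label. We write its points as triples $(\xi,\delta,c)$.

Let $\tau'$ be a face of $\tau$. Then $\sigma(\tau')\subset\sigma(\tau)$, $i(\tau')\leqslant i(\tau)$ and $J(\tau')\subset J(\tau)$. The labels are read off from the images in $\wt S$, and the $E_\Lambda$ of a given type are pairwise disjoint, as are the components of each $Z_{\Lambda,J}$. This gives the incidences in $D$:

\begin{itemize}
\item[$(**)$] the face above $\tau'$ of the simplex labelled $(\delta,c)$ has label $(\delta',c')$, where $\delta'$ is the face of $\delta$ of the required type and $c'$ is the component of $Z_{\Lambda(\delta'),J(\tau')}$ containing $c$.
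\end{itemize}

\begin{Prop}\label{prop.retraction}
The subcomplex $D_0\subset D$ defined by $\alpha_r(\xi)\leqslant a_r$ is a subdivision of $\Delta$. It is a strong deformation retract of $D$.
\end{Prop}

\begin{proof}
If $\alpha_r(\xi)\leqslant a_r$, then $J(\xi)=\varnothing$ and necessarily $c=Z_{\Lambda(\delta)}$. The set of such $\xi\in\mathbb R^r_{\geqslant0}$ is a simplex contained in $P$, with barycentric coordinates
$$b_m=\alpha_{rm}\xi_m/a_r\quad(0\leqslant m<r),\qquad b_r=1-\alpha_r(\xi)/a_r.$$
The type required of $\delta$ is $\{m\ ;\ b_m>0\}$. We send $(\xi,\delta,c)$ to the point of $\delta$ with coordinates $(b_m)$. By $(**)$, this is a piecewise affine homeomorphism from $D_0$ onto $\Delta$.

Now let $(\xi,\delta,c)$ be a point with $\alpha_r(\xi)\geqslant a_r$, and let $a_r/\alpha_r(\xi)\leqslant\mu\leqslant1$. We have
$$\sigma(\mu\xi)=\sigma(\xi),\qquad i(\mu\xi)<r,\qquad J(\mu\xi)\subset J(\xi).$$
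Hence $(\mu\xi,\delta,c_\mu)$ is a point of $D$, where $c_\mu$ is the component of $Z_{\Lambda(\delta),J(\mu\xi)}$ containing $c$. We let $\mu$ decrease linearly from $1$ to $a_r/\alpha_r(\xi)$, and we keep $D_0$ fixed. This moves $D$ into $D_0$.

To check continuity, consider a closed simplex of $D$ with label $(\delta,c)$ above an open simplex $\tau$ on which $\alpha_r>a_r$. The set
$$P'=\{\xi\in P\ ;\ \alpha_r(\xi)\geqslant a_r,\ \ \sigma(\xi)\subset\sigma(\tau),\ \ J(\xi)\subset J(\tau)\}$$
is a subcomplex of $P$. It contains $\overline\tau$ and is stable under the rescalings above. For $\xi\in P'$, let $\delta'$ be the face of $\delta$ of type $\sigma(\xi)$, and $c'$ the component of $Z_{\Lambda(\delta'),J(\xi)}$ containing $c$. By $(**)$, the map $\xi\mapsto(\xi,\delta',c')$ is a simplicial section of $D$ over $P'$. On our closed simplex, the homotopy is the rescaling in $P'$ followed by this section, so it is continuous.
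\end{proof}

\section{Uniformization in mixed characteristic}

We now pass to characteristic zero and prove Theorem 1 and Theorem 2 (ii).

\subsection{The variety $Y$}

Choose a finite field $\F_q$, with Witt ring $\mathsf W$, such that $\cS$ is defined over $\mathsf W$ and such that the $Z_\Lambda$, the $h_j$, the $s_j$ and the components in Proposition \ref{prop.strata} are defined over $\F_q$. The constructions of Section 3 then take place over $\F_q[[t]]$, and we keep the same notation.

Since $H^1(S,\omega^{d_j})=0$, the sections $h_j$ and $s_j$ lift to sections $\wt h_j$ and $\wt s_j$ of $\omega^{d_j}$ on $\cS$. The equations
$$\wt h_j=t^{a_j}\wt s_j\qquad(1\leqslant j\leqslant r)$$
define a projective $\mathsf W[[t]]$-scheme $\cX$. It is flat, because they form a regular sequence on the closed fibre. Its reduction modulo $p$ is $\cX^\flat$.

Let $N$ be large, $K=\mathrm{Frac}(\mathsf W)(\varpi)$ with $\varpi^N=p$, and let $\cX_\varpi$ be the $K^\circ$-scheme obtained by setting $t=\varpi$. Its generic fibre is the variety $Y$ of Theorem 2. By Propositions \ref{prop.model} and A.1, there is a projective strictly semistable model $\cY\to\cX_\varpi$ of $Y$ with the same special fibre as $\cY^\flat$. In particular $Y$ is smooth of dimension $r$. It is a complete intersection of ample divisors, so it is geometrically connected. Its canonical bundle is ample by adjunction and Lemma \ref{lemma.positivity} (i). This proves Theorem 1 (i).

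\subsection{The universal covering}

\noindent\textbf{(4.2.1)} By \cite[\S5, in particular Th. 5.2]{Ber99}, the generic fibre of a strictly semistable formal scheme has a strong deformation retraction onto its skeleton, which is homeomorphic to the dual complex of the special fibre. Each open simplex of the skeleton reduces to the generic point of the corresponding stratum. When the strata are geometrically irreducible, this remains true, with the same complex, after any non-Archimedean extension of the ground field.

Together with Proposition \ref{prop.retraction}, this exhibits $\Delta=\Gamma\backslash\cB(G,\Q_p)$ as a strong deformation retract of $Y^\an$. The building is contractible and $\Gamma$ acts freely on it. Hence $\pi_1(Y^\an)=\Gamma$, the embedding of $\Delta$ lifts to an equivariant closed embedding $\vartheta:\cB(G,\Q_p)\to\Omega$, and the deformation retraction lifts equivariantly. This proves Theorem 1 (ii).

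\vspace{0.2cm}
\noindent\textbf{(4.2.2)} The formal completion of $\cX_\varpi$ has special fibre $Z$ and generic fibre $Y^\an$. The $\Gamma$-covering $\cN\to Z$ is trivial locally for the Zariski topology. It is obtained by gluing copies of the $Z_\Lambda$, so it is defined over $\F_q$, and it lifts to a covering of this formal scheme. Its generic fibre $\Omega'$ is a topological $\Gamma$-covering of $Y^\an$, since it is trivial over each member of a finite cover by compact analytic domains.

By Proposition \ref{prop.strata}, the interior of a simplex $\delta$ of $\Delta\subset Y^\an$ reduces to the generic point of $Z_{\Lambda(\delta)}$. The lifts of this point to $\cN$ correspond to the lifts of $\Lambda(\delta)$ to the building, hence to the lifts of $\delta$, compatibly with passage to faces. The restriction of $\Omega'$ to $\Delta$ is therefore $\cB(G,\Q_p)\to\Delta$, and $\Omega'=\Omega$. Thus $\Omega$ has a formal model with special fibre $\cN$. This proves Theorem 1 (iii), and completes the proof of Theorems 1 and 2. \hfill$\Box$

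\begin{Rk}
1. Assume $r\geqslant2$. Then $\pi_1(Y^\an)$ is a higher rank lattice in a $p$-adic unitary group. On the other hand, by the Lefschetz theorem, the fundamental group of $Y(\mathbb C)$ is a lattice in the rank one group $\mathrm{PU}(2r,1)$, for any embedding of $K$ into $\mathbb C$.

2. By \cite{Ber00}, the weight zero part of the $\ell$-adic cohomology of $Y$ over an algebraic closure of $K$ is the group cohomology $H^*(\Gamma,\Q_\ell)$.
\end{Rk}

\section*{Appendix A: on close valued fields}

Let $\mathsf W$ be the Witt ring of $\F_q$ and $R=\mathsf W[[t]]$. For $N\geqslant1$, we view $K_N^\circ=\mathsf W[\varpi]/(\varpi^N-p)$ as an $R$-algebra through $t\mapsto\varpi$.

\begin{PropA}
Let $\cX$ be a flat projective $R$-scheme and $\cX^\flat$ its reduction modulo $p$. Assume that the blow-up $\cY^\flat$ of $\cX^\flat$ along an ideal $I$ containing a power of $t$ is strictly semistable over $\F_q[[t]]$. Then, for every large $N$, there is a projective strictly semistable $K_N^\circ$-scheme $\cY$ with a morphism to $\cX\otimes_RK_N^\circ$ which is an isomorphism on generic fibres. The special fibres of $\cY$ and $\cY^\flat$ are isomorphic over the closed fibre of $\cX$.
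\end{PropA}

\begin{proof}
Let $R_l$ be the localization of $R[p/t^l]$ at the maximal ideal $(t,p/t^l)$, and let $R_\infty$ be the increasing union of the $R_l$. A non-zero element of $R$ can be written $p^a(t^bu+pg)$, where $u\in R^\times$ and $g\in R$. It is thus the product of $p^at^b$ by a unit of $R_\infty$. For $(a,b)\in\mathbb Z^2$, either $p^at^b$ or its inverse belongs to $R_\infty$. Hence $R_\infty$ is a valuation ring. Sending all $p/t^l$ to $0$ defines a surjection $R_\infty\to\F_q[[t]]$.

Let $\cI\subset\cO_\cX$ be the preimage of $I$. It generates an ideal $\cI_\infty$ on $\cX\otimes_RR_\infty$, whose blow-up we denote by $\cY_\infty$. The powers $\cI_\infty^a$ are torsion-free, hence flat over $R_\infty$. So $\cY_\infty$ is flat and of finite type over $R_\infty$, and therefore of finite presentation \cite[I, Cor. 3.4.7]{RG}. By flatness, $\cI_\infty^a\otimes_{R_\infty}\F_q[[t]]$ has no $t$-torsion. Its surjection onto $I^a$ becomes an isomorphism after inverting $t$, so it is an isomorphism. Thus
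$$\cY_\infty\otimes_{R_\infty}\F_q[[t]]=\cY^\flat.$$

By \cite[8.8.2, 8.10.5 and 11.2.6]{EGA}, for some $l$ the scheme $\cY_\infty$ descends to a flat projective $R_l$-scheme $\cY_l$, with a morphism to $\cX\otimes_RR_l$ which is an isomorphism after inverting $t$. For $N\geqslant l+2$, the map $R\to K_N^\circ$ extends to $R_l$ by $p/t^l\mapsto\varpi^{N-l}$. We put $\cY=\cY_l\otimes_{R_l}K_N^\circ$.

The two maps from $R_l$ to $K_N^\circ/\varpi^2=\F_q[t]/t^2$, through $K^\circ_N$ and through $\F_q[[t]]$, coincide. Hence $\cY$ modulo $\varpi^2$ is isomorphic to $\cY^\flat$ modulo $t^2$. The two flat schemes therefore have the same special fibre. At each of its closed points they have the same dimension and the same Zariski tangent space, so $\cY$ is regular. Its special fibre is reduced, and all intersections of components of this fibre are smooth of the expected dimension. Thus $\cY$ is strictly semistable.
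\end{proof}

\end{document}
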